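\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{fact}{Fact}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\gb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\pt}{pt}

\numberwithin{equation}{section}

\title[Subspaces with given matching number]{On the maximum number of
subspaces in a family with given matching number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a family of $k$-dimensional subspaces of $\FF_q^n$ in which no
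$s+1$ members have a direct sum has size at most
\[
\max\Bigl\{\gb{ks+k-1}{k},\ \gb{n}{k}-q^{ks}\gb{n-s}{k}\Bigr\}
\]
for every prime power $q$ and all $n\ge k(s+1)$. This settles the Erd\H{o}s
Matching Conjecture for vector spaces. More generally, we find the maximum size
of a family in which any $r$ members span at most $d$ dimensions, for all values
of the parameters.
\end{abstract}

\maketitle

\section{Introduction}

Let $V=\FF_q^n$ have basis $e_1,\dots,e_n$ and put
$V_x=\langle e_1,\dots,e_x\rangle$. We write $\gb{V}{k}$ for the set of
$k$-dimensional subspaces of $V$ and $\gb{n}{k}$ for their number. For
$\cF\subset\gb{V}{k}$, the matching number $\nu(\cF)$ is the largest number of
members of $\cF$ whose sum is direct. Two families with matching number at most
$s$ suggest themselves:
\[
\cA_k=\gb{V_{ks+k-1}}{k}\qquad\text{and}\qquad
\cA_1=\Bigl\{U\in\gb{V}{k}: U\cap V_s\ne0\Bigr\}.
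\]
The second has $\gb{n}{k}-q^{ks}\gb{n-s}{k}$ members. Feng, Shangguan, Yang and
Zhang proposed the following.

\begin{conjecture}[\cite{FSYZ}]\label{conj}
If $n\ge k(s+1)$ and $\cF\subset\gb{V}{k}$ has $\nu(\cF)\le s$, then
\[
|\cF|\le\max\{|\cA_1|,|\cA_k|\}.
\]
\end{conjecture}

This is the $q$-analogue of the Matching Conjecture of Erd\H{o}s~\cite{E}. For
sets, the case $k=3$ is a theorem of Frankl~\cite{F17}; see~\cite{HHL} for $k=4$
and~\cite{CSW} for fixed $k$ and large $s$. For subspaces, the case $s=1$ is the
Erd\H{o}s--Ko--Rado theorem of Hsieh~\cite{Hs} and Frankl and Wilson~\cite{FW}.
The authors of~\cite{FSYZ} verified their conjecture for $k=2$, for $n=k(s+1)$,
and for $n$ beyond roughly $(2s+1)k-s$. For $k\ge3$ the remaining range includes
the values of $n$ at which the two constructions compete. (A different analogue,
which forbids pairwise trivial intersections, was studied by
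Ihringer~\cite{I}.)

\begin{theorem}\label{thm:emc}
Conjecture~\ref{conj} holds for all $q$, $n$, $k$ and $s$.
\end{theorem}

We prove more. Say that $\cF$ is $U(r,d)$ if $\dim(U_1+\dots+U_r)\le d$ for all
$U_1,\dots,U_r\in\cF$, repetitions allowed. The corresponding property of set
families was introduced by Frankl and Kupavskii~\cite{FK}. We assume throughout
that $r\ge2$ and $k\le d<\min\{n,rk\}$, since otherwise the problem is trivial.
Put
\[
c=rk-d,\qquad a=\Bigl\lceil\frac{c}{r-1}\Bigr\rceil,
\]
so that $1\le a\le k$, and for $a\le\ell\le k$ let
\[
\cA_\ell=\Bigl\{U\in\gb{V}{k}:\dim(U\cap V_{r\ell-c})\ge\ell\Bigr\}.
\]
Any $r$ members of $\cA_\ell$ span at most $(r\ell-c)+r(k-\ell)=d$ dimensions.

\begin{theorem}\label{thm:main}
If $\cF\subset\gb{V}{k}$ is $U(r,d)$, then
\[
|\cF|\le\max\{|\cA_a|,|\cA_k|\}.
\]
For $r\ge3$, equality is possible only if $\cF$ is the image of $\cA_a$ or
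$\cA_k$ under an automorphism of $V$.
\end{theorem}

Theorem~\ref{thm:emc} is the case $r=s+1$, $d=rk-1$. Passing to annihilators
turns $U(r,d)$ into the property of being $r$-wise $t$-intersecting, with
$t=n-d$. So Theorem~\ref{thm:main} also solves the $r$-wise $t$-intersection
problem for subspaces of a given dimension. The case $t=1$ is due to Chowdhury
and Patk\'os~\cite{CP}. The case $r=2$ is the theorem of Frankl and
Wilson~\cite{FW}: if $n\ge2k-c$ and any two members of $\cF$ meet in dimension
at least $c$, then $|\cF|\le\max\{\gb{n-c}{k-c},\gb{2k-c}{k}\}$. We quote this
case and prove the theorem for $r\ge3$.

The plan of the proof comes from Frankl~\cite{F17}. He passes to a stable family
and writes its size as a sum of weights. He then compares it with a reference
family, balancing the extra edges against the edges that they force to be
missing, for the two values of $n$ at which the constructions change places. To
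follow this plan we need a shifting operation for subspaces. We get one by
degenerating the span of $\cF$ in the exterior algebra. Such degenerations are
familiar from algebraic shifting~\cite{Ka} and from \cite{Kn,SW,Wo}. What we add
is that, when they are performed one coordinate at a time, the number of
$\FF_q$-points of the Grassmannian in the span never decreases. The resulting
weights grow geometrically. For this reason two well-chosen extra edges can
replace the averaging over triples of matching edges used in~\cite{F17}.

\section{Notation, tools}

A $k$-subset $A$ of $[n]=\{1,\dots,n\}$ is written $(x_1,\dots,x_k)$ with
$x_1<\dots<x_k$. We also describe it by the numbers $\lambda_i=x_i-i$, which form
an arbitrary sequence with
\[
0\le\lambda_1\le\dots\le\lambda_k\le N,\qquad N=n-k.
\]
We write $B\ll A$ if the $i$-th element of $B$ is at most the $i$-th element of
$A$ for every $i$. A family $\cG\subset\binom{[n]}{k}$ is \underline{stable} if
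it is closed downwards under $\ll$. It is $U(r,d)$ if the union of any $r$ of its
members has at most $d$ elements.

\begin{definition}
The \underline{weight} of $A$ is $w(A)=q^{\lambda_1+\dots+\lambda_k}$, and
$w(\cG)=\sum_{A\in\cG}w(A)$.
\end{definition}

The monomials $e_A=e_{x_1}\wedge\dots\wedge e_{x_k}$ form a basis of
$\Lambda^kV$. Let $W(\cG)$ be the span of the $e_A$ with $A\in\cG$. For
$U\in\gb{V}{k}$ let $\omega_U$ be the wedge product of a basis of $U$; it is
determined up to a nonzero scalar.

\begin{definition}
The \underline{points} of a linear subspace $W\subset\Lambda^kV$ are the members
of $\pt(W)=\{U\in\gb{V}{k}:\omega_U\in W\}$.
\end{definition}

Let $\cB_\ell$ be the stable family of all $A\in\binom{[n]}{k}$ with
$x_\ell\le r\ell-c$.

\begin{fact}\label{fact:count}
If $\cG$ is stable, then $|\pt(W(\cG))|=w(\cG)$. Moreover
$\pt(W(\cB_\ell))=\cA_\ell$, and so $|\cA_\ell|=w(\cB_\ell)$.
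\end{fact}

\begin{proof}
Given $U$, let $x_i$ be the least $x$ with $\dim(U\cap V_x)=i$, and let
$A=(x_1,\dots,x_k)$. Then $U$ has a unique basis whose $i$-th vector is
$e_{x_i}$ plus a combination of the $\lambda_i$ vectors $e_y$ with $y<x_i$,
$y\notin A$. Hence exactly $w(A)$ subspaces give the set $A$. The wedge product
of this basis is $e_A$ plus a combination of other monomials $e_B$ with
$B\ll A$. So $U$ is a point of $W(\cG)$ if and only if $A\in\cG$. Finally,
$U\in\cA_\ell$ if and only if $A\in\cB_\ell$.
\end{proof}

For a linear functional $\varphi$, the contraction $\iota_\varphi$ is the linear
map given by
\[
\iota_\varphi(v_1\wedge\dots\wedge v_m)=\sum_{i=1}^m(-1)^{i-1}\varphi(v_i)\,
v_1\wedge\dots\wedge v_{i-1}\wedge v_{i+1}\wedge\dots\wedge v_m .
\]

\begin{definition}
A subspace $W\subset\Lambda^kV$ is \underline{null} if
\begin{equation}\label{eq:null}
D_1\omega_1\wedge\dots\wedge D_r\omega_r=0
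\end{equation}
whenever $\omega_1,\dots,\omega_r\in W$, each $D_i$ is a product of contractions
(possibly empty), and the product in~\eqref{eq:null} lies in $\Lambda^{d+1}V$.
\end{definition}

The left side of~\eqref{eq:null} is linear in each $\omega_i$ and in each
functional, so it is enough to test it on spanning sets. Automorphisms of $V$
preserve nullity, dimension and the number of points.

\begin{fact}\label{fact:null}
(i) If $\cF$ is $U(r,d)$, then the span of $\{\omega_U:U\in\cF\}$ is null.

(ii) If $W(\cG)$ is null, then $\cG$ is $U(r,d)$.
\end{fact}

\begin{proof}
(i) Contractions of $\omega_U$ lie in the exterior algebra of $U$. So for
$\omega_i=\omega_{U_i}$ the product in~\eqref{eq:null} lies in
$\Lambda^{d+1}(U_1+\dots+U_r)=0$.

(ii) If $|A_1\cup\dots\cup A_r|>d$, choose disjoint sets $A_i'\subset A_i$ of
total size $d+1$. Each $e_{A_i'}$ arises from $e_{A_i}$ by contractions, and the
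wedge product of the $e_{A_i'}$ is not zero.
\end{proof}

Section~\ref{sec:shift} reduces Theorem~\ref{thm:main} to a weighted problem on
stable families. Section~\ref{sec:facts} shows which sets such a family must
miss, and Section~\ref{sec:weights} estimates the weights. The two ranges of $n$
are treated in Sections~\ref{sec:above} and~\ref{sec:below}.
Section~\ref{sec:beyond} deals with equality and gives an application to codes.

\section{Why shifting works for subspaces}\label{sec:shift}

Fix $j\in[n]$, put $e=e_j$, and let $H$ be the span of the other basis vectors.
Then $\Lambda^kV=\Lambda^kH\oplus(e\wedge\Lambda^{k-1}H)$. Let $\pi=\pi_j$ be the
projection onto the first summand.

\begin{definition}
The \underline{compression} of a subspace $W\subset\Lambda^kV$ at $j$ is
\[
C_j(W)=\pi(W)\oplus(W\cap\ker\pi).
\]
\end{definition}

Clearly $\dim C_j(W)=\dim W$ and $C_j(W)\cap\ker\pi=W\cap\ker\pi$.

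Let $U\in\gb{V}{k}$. If $e\in U$, then $\omega_U\in\ker\pi$. If $e\notin U$, then
$U=\{h+\varphi(h)e:h\in Y\}$ for a unique $Y\in\gb{H}{k}$ and a unique functional
$\varphi$ on $Y$. We say that $U$ lies \underline{over} $Y$. Since $e\wedge e=0$,
we may take
\begin{equation}\label{eq:lift}
\omega_U=\omega_Y+e\wedge\iota_\varphi\omega_Y .
\end{equation}
This expression is affine in $\varphi$, which is the reason for the next lemma.

\begin{lemma}\label{lem:points}
The spaces $W$ and $C_j(W)$ have the same points containing $e$. Over each
$Y\in\gb{H}{k}$, the space $C_j(W)$ has at least as many points as $W$. In
particular $|\pt(C_j(W))|\ge|\pt(W)|$.
\end{lemma}

\begin{proof}
The first statement holds because the two spaces meet $\ker\pi$ in the same
subspace. Fix $Y$. If $\omega_Y\notin\pi(W)$, then by~\eqref{eq:lift} neither
space has a point over $Y$. Suppose that $\omega_Y\in\pi(W)$, and consider the
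linear space
\[
\Phi=\{\varphi\in Y^*:e\wedge\iota_\varphi\omega_Y\in W\}.
\]
The points of $C_j(W)$ over $Y$ correspond exactly to the members of $\Phi$. If
$\varphi$ and $\varphi'$ both give points of $W$ over $Y$, then subtracting the
two expressions~\eqref{eq:lift} shows that $\varphi-\varphi'\in\Phi$. So $W$ has
at most $|\Phi|$ points over $Y$.
\end{proof}

\begin{lemma}\label{lem:null}
If $W$ is null, then so is $C_j(W)$.
\end{lemma}

\begin{proof}
Grade the exterior algebra by the degree in $e$. For $0\ne\omega\in W$ let
$\omega^-$ be the nonzero homogeneous part of $\omega$ of lowest degree. These
elements span $C_j(W)$. So it suffices to check~\eqref{eq:null} for
$\omega_1^-,\dots,\omega_r^-$, with all functionals taken from the basis dual to
$e_1,\dots,e_n$. For such functionals the left side of~\eqref{eq:null} is a
multilinear map $\Psi$ which sends homogeneous arguments to a homogeneous
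element. The degree of that element is the sum of the degrees of the arguments
minus a constant. Therefore $\Psi(\omega_1^-,\dots,\omega_r^-)$ is a homogeneous
part of $\Psi(\omega_1,\dots,\omega_r)=0$.
\end{proof}

\begin{theorem}\label{thm:shift}
Every subspace $W\subset\Lambda^kV$ can be transformed, by finitely many
compressions and automorphisms of $V$, into $W(\cG)$ for some stable family
$\cG$. This family satisfies
\[
|\cG|=\dim W\qquad\text{and}\qquad w(\cG)\ge|\pt(W)|.
\]
If $W$ is null, then $\cG$ is $U(r,d)$.
\end{theorem}

\begin{proof}
The space $C_j(W)$ is invariant under $\pi_j$. As the projections commute, it is
also invariant under every $\pi_i$ that leaves $W$ invariant. So after applying
$C_1,\dots,C_n$ we have a space that is invariant under all the $\pi_i$ and
$1-\pi_i$. Such a space is spanned by monomials. Call it $W(\cG)$.

For $i<j$ let $\gamma$ be the automorphism which sends $e_j$ to $e_j+e_i$ and
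fixes the other basis vectors. If $j\in A$ and $i\notin A$, put
$A'=(A\setminus\{j\})\cup\{i\}$; then $\gamma e_A=e_A\pm e_{A'}$. All other
monomials are fixed by $\gamma$. Let $\cG'$ be obtained from $\cG$ by the usual
shift, which replaces $A$ by $A'$ whenever $A'$ is defined and is not in $\cG$.
If $A\in\cG$ is not replaced, then $e_A\in\gamma W(\cG)$, and hence
$e_A\in C_j(\gamma W(\cG))$. If it is replaced, then
$e_{A'}=\pm\pi_j(\gamma e_A)\in C_j(\gamma W(\cG))$. Comparing dimensions gives
\[
C_j(\gamma W(\cG))=W(\cG').
\]
If $\cG$ is not stable, then some shift changes it and lowers the total sum of
the elements of its members. So we reach a stable family after finitely many
steps. The remaining statements follow from Lemmas~\ref{lem:points}
and~\ref{lem:null} and Facts~\ref{fact:count} and~\ref{fact:null}(ii).
\end{proof}

Call a stable $U(r,d)$ family \underline{mixed} if it is contained in neither
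$\cB_a$ nor $\cB_k$. The next four sections prove the following.

\begin{proposition}\label{prop:mixed}
If $r\ge3$ and $\cG$ is mixed, then $w(\cG)<\max\{w(\cB_a),w(\cB_k)\}$.
\end{proposition}

This implies the inequality in Theorem~\ref{thm:main}. Indeed, by
Fact~\ref{fact:null}(i) and Theorem~\ref{thm:shift} there is a stable $U(r,d)$
family $\cG$ with $|\cF|\le w(\cG)$. Whether it is mixed or not, its weight is at
most $\max\{w(\cB_a),w(\cB_k)\}=\max\{|\cA_a|,|\cA_k|\}$.

\section{Some facts on stable families}\label{sec:facts}

From now on $r\ge3$ and $\cG$ is a stable $U(r,d)$ family. We put
\[
s=r-1\ge2,\qquad u=k-a,\qquad M_\ell=s\ell-c,\qquad p=M_a,\qquad M=M_k=d-k.
\]
Thus $\cB_\ell$ is defined by $\lambda_\ell\le M_\ell$. Also $a$ is the least
$\ell$ with $M_\ell\ge0$, and $M=p+us$.

The following lemma and its first consequence are standard in the theory of
shifting (cf.~\cite{F87,FK}). We include the proofs.

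\begin{lemma}\label{lem:hall}
For any $A_1,\dots,A_r\in\cG$ there is an $x\in[d]$ with
\[
|A_1\cap[x]|+\dots+|A_r\cap[x]|\ge x+c .
\]
\end{lemma}

\begin{proof}
Suppose not. List the elements of $A_1,\dots,A_r$ with multiplicity as
$y_1\le\dots\le y_{rk}$. Then $y_{c+x}\ge x+1$ for $0\le x\le d$. Hence $[d+1]$
can be partitioned into sets $X_1,\dots,X_r$ such that for each $i$ there is an
injection $f\colon X_i\to A_i$ with $f(y)\ge y$ for all $y$. Among all
$B_i\ll A_i$ admitting such an injection from $X_i$, choose one with the smallest
sum. Then $X_i\subset B_i$, since for $y\in X_i\setminus B_i$ we could replace
$f(y)$ by $y$. The sets $B_i$ belong to $\cG$ and cover $[d+1]$, a contradiction.
\end{proof}

\begin{fact}\label{fact:union}
$\cG\subset\cB_a\cup\cB_{a+1}\cup\dots\cup\cB_k$.
\end{fact}

\begin{proof}
Apply the lemma to $r$ copies of $A\in\cG$ and put $\ell=|A\cap[x]|$. Then
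$\ell\ge1$ and $x_\ell\le x\le r\ell-c$. So $0\le\lambda_\ell\le M_\ell$, which
also gives $\ell\ge a$.
\end{proof}

In particular there is no mixed family if $u=0$. So let $u\ge1$, whence $k\ge2$
and $M\ge2$, and let $\cG$ be mixed. By stability $\cG$ contains the lowest set
outside $\cB_k$ and the lowest set outside $\cB_a$. These are
\[
B=[k-1]\cup\{d+1\}\qquad\text{and}\qquad B'=[a-1]\cup\{a+p+1,\dots,k+p+1\}.
\]
Each of these two extra edges restricts all the other members of $\cG$.

\begin{fact}\label{fact:clique}
Every $A\in\cG$ satisfies $\lambda_{k-i}\le M-i-1$ for some $i$ with $0\le i<k$.
\end{fact}

\begin{proof}
Apply Lemma~\ref{lem:hall} to $B$ and $s$ copies of $A$, and put
$\ell=|A\cap[x]|$. Since $x\le d$, we get $s\ell+\min\{x,k-1\}\ge x+c$. Hence
$\ell\ge1$ and $x_\ell\le x\le s\ell+k-1-c$. With $i=k-\ell$ this reads
$\lambda_{k-i}\le M-i(s-1)-1$, and $s\ge2$.
\end{proof}

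\begin{fact}\label{fact:cover}
Every $A\in\cG$ satisfies at least one of the following:
\[
\text{(i) }\lambda_a<p,\qquad\text{(ii) }\lambda_k\le M,\qquad
\text{(iii) }u\ge2\text{ and }\lambda_{a+1}<M.
\]
\end{fact}

\begin{proof}
Apply Lemma~\ref{lem:hall} to $B'$ and $s$ copies of $A$, and put
$\ell=|A\cap[x]|$. Then $s\ell+|B'\cap[x]|\ge x+c$. As $|B'\cap[x]|\le x$, we
have $\ell\ge a$.

If $\ell=a$, then $|B'\cap[x]|\ge x-p$. But $|B'\cap[x]|\le x-p-1$ whenever
$x\ge a+p$. So $x_a\le x<a+p$, which is (i).

If $\ell>a$, then $x_\ell\le x\le s\ell+k-c$, that is,
$\lambda_\ell\le M-(k-\ell)(s-1)$. This gives (ii) for $\ell=k$ and (iii) for
$a<\ell<k$.
\end{proof}

\section{Estimating the weights}\label{sec:weights}

Put $z=1/q$. Let $g(i,j)$ be the sum of $z^{\mu_1+\dots+\mu_i}$ over all integer
sequences with $0\le\mu_1\le\dots\le\mu_i\le j$, that is, over all partitions in
an $i\times j$ box. Then $g(i,j)=g(j,i)=q^{-ij}\gb{i+j}{i}$ is nondecreasing in
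$i$ and $j$, and
\[
g(i,j)\le P_i,\qquad\text{where } P_i=\prod_{h=1}^i\frac1{1-z^h},\quad P_0=1.
\]
We shall cut the sequence $\lambda$ into blocks and use the following repeatedly.
The nondecreasing blocks of length $i$ with entries in $[b-j,b]$ have total
weight $q^{ib}g(i,j)$. Those with entries at most $b$ have total weight at most
$q^{ib}P_i$.

\begin{definition}
Adapting a term from~\cite{F17}, we call $n_0=d+as$ the \underline{pivotal}
number. We put $\tau=n-n_0$ and $E=kM$.
\end{definition}

Thus $N=M+as+\tau$ and $w(\cB_k)=q^Eg(k,M)$. For $\ell=k-i$, the heaviest member
of $\cB_\ell$ has weight $q^{\ell M_\ell+iN}$, and substituting $M_\ell=M-is$
gives
\begin{equation}\label{eq:exp}
\ell M_\ell+iN=E+i\tau-si(u-i).
\end{equation}
In particular $ap+uN=E+u\tau$. So at $n=n_0$ the heaviest members of $\cB_a$ and
$\cB_k$ have the same weight.

\begin{claim}\label{cl:R}
$w(\cG\cap\cB_k)\le q^ER$, where
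\[
R=z^kP_k+\sum_{i=1}^{k-1}z^{(i+1)(k-i)}P_{k-i}\,g(i-1,i-1).
\]
\end{claim}

\begin{proof}
For $A\in\cG\cap\cB_k$ put $\mu_i=M-\lambda_{k-i}$. Then
$0\le\mu_0\le\dots\le\mu_{k-1}$ and $w(A)=q^Ez^{\mu_0+\dots+\mu_{k-1}}$. By
Fact~\ref{fact:clique} there is a least $i$ with $\mu_i\ge i+1$. For this $i$,
the block $\mu_i,\dots,\mu_{k-1}$ contributes a factor of at most
$z^{(i+1)(k-i)}P_{k-i}$. If $i\ge1$, then $\mu_0=0$ and
$\mu_1,\dots,\mu_{i-1}\le i-1$, so the other entries contribute a factor of at
most $g(i-1,i-1)$.
\end{proof}

For $1\le i\le u-1$ put $S_i=z^{si(u-i)}P_{k-i}P_i$, with one exception: if $k=3$
and $u=2$, put $S_1=z^sg(2,s-1)P_1$. Let $S=S_1+\dots+S_{u-1}$.

\begin{claim}\label{cl:S}
$\displaystyle w\bigl(\cG\setminus(\cB_a\cup\cB_k)\bigr)\le
q^E\sum_{i=1}^{u-1}q^{i\tau}S_i$.
\end{claim}

\begin{proof}
By Fact~\ref{fact:union}, each of these sets lies in some $\cB_\ell$ with
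$\ell=k-i$ and $1\le i\le u-1$. We have
$w(\cB_\ell)\le q^{\ell M_\ell+iN}P_\ell P_i$, and we apply~\eqref{eq:exp}. In
the exceptional case $a=1$ and $\ell=2$. A set in $\cB_2\setminus\cB_1$ has
$M_2-(s-1)\le\lambda_1\le\lambda_2\le M_2$, so $P_2$ may be replaced by
$g(2,s-1)$.
\end{proof}

Only $q=2$ needs a real computation. For $z=\frac12$ we have
\begin{gather*}
P_1=2,\qquad P_2=\tfrac83,\qquad P_3=\tfrac{64}{21},\qquad
P_4=\tfrac{1024}{315},\qquad P_i<3.47\ \text{ for all } i,\\
g(1,1)=\tfrac32,\qquad g(2,1)=\tfrac74,\qquad g(2,2)=\tfrac{35}{16},\qquad
g(2,3)=\tfrac{155}{64}.
\end{gather*}

\begin{claim}\label{cl:num}
For $z=\frac12$ the following bounds hold.
\[
\begin{array}{c|ccc}
 & k=2 & k=3 & k\ge4\\ \hline
R\le & 7/6 & 0.93 & 0.59\\
S\le & 0 & 7/8 & 1.74
\end{array}
\]
\end{claim}

\begin{proof}
For $k=2,3,4$ the value of $R$ is, respectively,
\[
\tfrac23+\tfrac12,\qquad \tfrac8{21}+\tfrac16+\tfrac38,\qquad
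\tfrac{64}{315}+\tfrac1{21}+\tfrac1{16}+\tfrac{35}{128}.
\]
Let $k\ge5$. The first and the last term of $R$ add up to at most
$3\cdot3.47\cdot2^{-k}$. In each of the other $k-2$ terms we have
$(i+1)(k-i)\ge2(k-1)$. Hence
\[
R\le10.41\cdot2^{-k}+3.47^2(k-2)4^{1-k}<0.47 .
\]

If $u=1$, then $S=0$; this covers $k=2$. Let $k=3$ and $u=2$. Then
$S=\frac14\cdot\frac74\cdot2=\frac78$ for $s=2$, and
$S\le\frac18\cdot\frac83\cdot2=\frac23$ for $s\ge3$. Let $k\ge4$. For $u=2$ we
get $S\le\frac14\cdot3.47\cdot2<1.74$. For $u\ge3$ we use $i(u-i)\ge u-1$ to get
$S\le3.47^2(u-1)4^{1-u}<1.51$.
\end{proof}

The larger values of $q$ are covered by the next observation. It applies to sums
involving $R$ and $S$, because neither has a term of degree less than two in $z$.

\begin{fact}\label{fact:q3}
Let $f(z)$ be a power series with nonnegative coefficients and no terms of degree
less than two. If $f(\frac12)\le2.4$, then $f(z)<1+z$ for $0<z\le\frac13$.
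\end{fact}

\begin{proof}
We have $f(z)\le4z^2f(\frac12)\le9.6z^2\le3.2z<1+z$.
\end{proof}

\section{From the pivotal number upwards}\label{sec:above}

Here the reference family is $\cB_a$.

\begin{proposition}\label{prop:above}
If $n\ge n_0$ and $\cG$ is mixed, then $w(\cG)<w(\cB_a)$.
\end{proposition}

\begin{proof}
Consider the sets with
\[
\lambda_1=\dots=\lambda_a=p,\qquad\lambda_{a+1}\ge M,\qquad\lambda_k>M.
\]
They belong to $\cB_a$, and by Fact~\ref{fact:cover} all of them are missing from
$\cG$. Their total weight is $q^{E+u\tau}L$, where
\[
L=g(u,N-M)-z^{u(N-M)}.
\]
Since $\tau\ge0$, Claims~\ref{cl:R} and~\ref{cl:S} show that the extra sets,
those of $\cG\setminus\cB_a$, have total weight at most $q^{E+u\tau}(R+S)$. So it
suffices to prove that $R+S<L$.

The number $L$ counts all partitions in a $u\times(N-M)$ box except the full box.
Hence $L\ge g(i,j)-z^{ij}$ whenever $i\le u$ and $j\le N-M$. Note that
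$N-M\ge as\ge2a$. In particular $L\ge1+z$ always holds.

First let $q=2$. We use Claim~\ref{cl:num} in three cases.
\begin{itemize}
\item[(a)] $u=1$. Then $R+S\le\frac76<\frac32\le L$.
\item[(b)] $u=2$ and $k=3$. Then $L\ge g(2,2)-z^4=\frac{17}8$, while
$R+S<1.81$.
\item[(c)] $u\ge2$ and $k\ge4$. Then $u\ge3$ or $a\ge2$, so the box contains a
$3\times2$ or a $2\times3$ box. Hence $L\ge g(2,3)-z^6=\frac{154}{64}>2.4$, while
$R+S\le2.33$.
\end{itemize}
For $q\ge3$, Fact~\ref{fact:q3} now gives $R+S<1+z\le L$.
\end{proof}

\section{Below the pivotal number}\label{sec:below}

Here the reference family is $\cB_k$.

\begin{proposition}\label{prop:below}
If $n<n_0$ and $\cG$ is mixed, then $w(\cG)<w(\cB_k)$.
\end{proposition}

\begin{proof}
Regarded as a family on $[n_0-1]$, the family $\cG$ is still mixed, and neither
weight changes. So we may assume that $\tau=-1$. Then $ap+uN=E-u$ and
$N-M=as-1$.

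By Claims~\ref{cl:R} and~\ref{cl:S}, the members of $\cG$ that lie in $\cB_k$ or
outside $\cB_a$ have total weight at most $q^E(R+zS)$. By Fact~\ref{fact:cover}
the other members are of two kinds.

The sets of the first kind have $\lambda_a\le p-1$. Their total weight is at most
\[
q^{a(p-1)+uN}P_aP_u=q^EI,\qquad\text{where } I=(z^aP_a)(z^uP_u).
\]
The sets of the second kind exist only for $u\ge2$. They have $\lambda_a=p$ and
$\lambda_{a+1}\le M-1$, so their total weight is at most
\[
q^{ap+(M-1)+(u-1)N}P_{a-1}P_1P_{u-1}=q^{E-u-as}P_{a-1}P_1P_{u-1}\le q^EJ,
\]
where
\[
J=z^{a+1}(z^{a-1}P_{a-1})(zP_1)(z^{u-1}P_{u-1}).
\]
For $u=1$ we put $J=0$. As $M\ge2$, we have $w(\cB_k)\ge q^Eg(k,2)$. It remains
to prove that
\begin{equation}\label{eq:last}
R+zS+I+J<g(k,2).
\end{equation}

Let $q=2$. Then $z^iP_i\le1$ for all $i\ge0$, and $z^iP_i\le\frac23$ for
$i\ge2$. Hence $J\le\frac14$ and $I\le1$. For $k\ge3$ we have $I\le\frac23$,
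because $a$ or $u$ is at least $2$. By Claim~\ref{cl:num} the left side
of~\eqref{eq:last} is at most
\[
\begin{array}{ll}
\frac76+1<\frac{35}{16}=g(2,2) & \text{for } k=2,\\[3pt]
0.93+0.44+0.67+0.25=2.29 & \text{for } k=3,\\[3pt]
0.59+0.87+0.67+0.25=2.38 & \text{for } k\ge4.
\end{array}
\]
In the last two cases $g(k,2)\ge\frac{155}{64}>2.4$. So~\eqref{eq:last} holds for
$q=2$.

The series $I$ and $J$ have no terms of degree less than two. So for $q\ge3$,
Fact~\ref{fact:q3} shows that the left side of~\eqref{eq:last} is less than
$1+z\le g(k,2)$.
\end{proof}

Propositions~\ref{prop:above} and~\ref{prop:below} give
Proposition~\ref{prop:mixed}. This completes the proof of the inequality in
Theorem~\ref{thm:main}, and with it the proof of Theorem~\ref{thm:emc}.

\section{Uniqueness, and an application to codes}\label{sec:beyond}

Fix $\ell\in\{a,k\}$ and put $\sigma=r\ell-c$. For $T\in\gb{V}{\sigma}$ let $W_T$
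be the span of all $\omega_U$ with $\dim(U\cap T)\ge\ell$. By
Fact~\ref{fact:count} we have $W_{V_\sigma}=W(\cB_\ell)$. Hence the points of
$W_T$ are exactly these subspaces $U$. Also, in any basis of $V$ that contains a
basis of $T$, the space $W_T$ is spanned by the monomials with at least $\ell$
factors from $T$.

\begin{lemma}\label{lem:back}
If $C_j(W)=W_T$ and $|\pt(W)|=|\pt(W_T)|$, then $W=W_{T'}$ for some
$T'\in\gb{V}{\sigma}$.
\end{lemma}

\begin{proof}
Let $e$, $H$ and $\pi$ be as in Section~\ref{sec:shift}. By
Lemma~\ref{lem:points}, the spaces $W$ and $W_T$ have the same points containing
$e$, and equally many points over each $Y\in\gb{H}{k}$.

We first show that $e\in T$ or $T\subset H$. Suppose not, and choose an
$\ell$-dimensional $T_0\subset T$ with $T_0\not\subset H$. We have
$n-\sigma-1\ge d-\sigma=r(k-\ell)$, so there is a $U\in\gb{V}{k}$ with
$U\cap(T+\langle e\rangle)=T_0$. This $U$ is a point of $W_T$ and lies over some
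$Y$. Since $W_T$ is invariant under $\pi$, the subspace $Y$ is a point of $W_T$
too. But $Y\cap T\subset(T_0+\langle e\rangle)\cap T\cap H=T_0\cap H$, which has
dimension $\ell-1$. This is a contradiction.

\smallskip
(a) $e\in T$. If $U$ lies over $Y$, then $\dim(U\cap T)=\dim(Y\cap T)$. So either
all or none of the subspaces over $Y$ are points of $W_T$. Therefore
$\pt(W)=\pt(W_T)$. It follows that $W\supset W_T$, and the dimensions are equal.

\smallskip
(b) $T\subset H$. Choose a basis $f_1,\dots,f_{n-1}$ of $H$ whose first $\sigma$
vectors span $T$. The space $K=W\cap\ker\pi=W_T\cap\ker\pi$ is spanned by the
$e\wedge f_X$ with $|X|=k-1$ and $|X\cap[\sigma]|\ge\ell$. For each $k$-set
$A\subset[n-1]$ with $|A\cap[\sigma]|\ge\ell$, the space $W$ has a point over
$\langle f_i:i\in A\rangle$. So it contains an element
\[
\theta_A=f_A+e\wedge\iota_{\varphi_A}f_A .
\]
Modulo $K$, the value $\varphi_A(f_i)$ matters only if $|A\cap[\sigma]|=\ell$ and
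$i\in A\cap[\sigma]$.

We claim that in this situation $\varphi_A(f_i)$ does not depend on $A$. Any two
admissible sets are joined by a chain of admissible sets in which one element is
exchanged at a time. So let $A=X\cup\{y\}$ and $A'=X\cup\{y'\}$ be distinct and
admissible, with $i\in X$. Choose signs so that $f_A=f_X\wedge f_y$ and
$f_{A'}=f_X\wedge f_{y'}$. The subspace $Y$ with
$\omega_Y=f_X\wedge(f_y+f_{y'})$ is a point of $W_T$. Hence $W$ contains an
element $\theta=\omega_Y+e\wedge\iota_\psi\omega_Y$, and
$\theta_A+\theta_{A'}-\theta\in K$. The monomials $e\wedge f_{A\setminus\{i\}}$
and $e\wedge f_{A'\setminus\{i\}}$ do not occur in elements of $K$. Comparing
their coefficients gives $\varphi_A(f_i)=\psi(f_i)=\varphi_{A'}(f_i)$, as
claimed.

Let $\varphi$ be a functional on $H$ that takes these common values on
$f_1,\dots,f_\sigma$. Let $\gamma$ be the automorphism with $\gamma e=e$ and
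$\gamma h=h+\varphi(h)e$ for $h\in H$. It fixes $K$ pointwise, and
$\gamma f_A\equiv\theta_A$ modulo $K$. So $W_{\gamma T}=\gamma W_T\subset W$, and
the dimensions are equal.
\end{proof}

Now let $r\ge3$ and suppose that $\cF$ attains the bound in
Theorem~\ref{thm:main}. Apply Theorem~\ref{thm:shift} to the span $W$ of
$\{\omega_U:U\in\cF\}$. Then $\cF=\pt(W)$, and the number of points stays the
same at every step. By Proposition~\ref{prop:mixed} the final family is not
mixed, so it equals $\cB_\ell$ for some $\ell\in\{a,k\}$. Going through the steps
backwards with Lemma~\ref{lem:back}, we find that $W=W_T$ for some $T$. Thus
$\cF$ is an image of $\cA_\ell$, and Theorem~\ref{thm:main} is proved.

\medskip
Theorem~\ref{thm:shift} has a consequence that does not involve matchings. The
Grassmann code is the linear code whose generator matrix has the columns
$\omega_U$, $U\in\gb{V}{k}$. Its $j$-th generalized Hamming weight $d_j$ is the
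minimum of $\gb{n}{k}-|\pt(W)|$ over all $W\subset\Lambda^kV$ of codimension $j$.
For stable $\cG$, the set $\pt(W(\cG))$ is a union of Schubert varieties with
respect to one flag. Hansen, Johnsen and Ranestad~\cite{HJR} studied these
Schubert unions and raised the question of whether they give all the $d_j$. For
$k=2$ this was proved in~\cite{GJPP}. Theorem~\ref{thm:shift} and
Fact~\ref{fact:count} give it for every $k$.

\begin{theorem}
For all $q$, $n$, $k$ and $1\le j\le\binom nk$,
\[
d_j=\gb{n}{k}-\max\Bigl\{w(\cG):\cG\subset\binom{[n]}{k}\text{ is stable},\
|\cG|=\binom nk-j\Bigr\}.
\]
\end{theorem}

For $q=1$ all weights are equal to one, and the weighted problem with $c=1$
becomes the original conjecture of Erd\H{o}s. Our estimates need $q\ge2$ and say
nothing about that case.

\end{document}
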